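\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\head}[1]{\par\medskip\noindent\underline{#1}\par\nobreak\noindent}
\newcommand{\stopproof}{\ \ \rule{0.5em}{0.5em}\par\medskip}

\begin{document}
\title{Gaussian quadrature and the strong Szeg\H{o} theorem for matrix valued weights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The strong Szeg\H{o} theorem is proved for positive matrix measures in necessary and sufficient form, and its constant is identified as the minimum of an explicit variational problem. The weight $W$ has to be of class $H^{1/2}$ for the Riemannian distance between positive definite matrices; the scalar condition $\log W\in H^{1/2}$ is not sufficient. The theorem is then used to find the second order behaviour of the error constants of matrix Gaussian quadrature.
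\end{abstract}

\section{Introduction}
Our purpose is to find all positive matrix measures for which the strong Szeg\H{o} limit theorem holds, and to apply the answer to the error of Gaussian quadrature. Sinap and Van Assche \cite{SVA} constructed Gaussian formulas for a $p\times p$ weight matrix and showed that their degree of precision is exactly $2n-1$. The determinant of the error in degree $2n$ is a quotient of consecutive moment determinants, and for $p=1$ these are governed by two theorems of Szeg\H{o}. Let $D_n$ be the Toeplitz determinants of a measure on the unit circle, $W$ its density and $G$ the geometric mean of $\det W$. The first theorem says that $D_{n+1}/D_n\to G$. The second, in the final form due to Ibragimov and Golinskii \cite{Ib,GI}, says that $D_n/G^n$ has a finite limit $E$ if and only if the measure is absolutely continuous and $\log W$ belongs to the Sobolev space $H^{1/2}$.

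We will show that for every $p$ the limit $E$ is finite if and only if the measure is absolutely continuous, $W$ is invertible almost everywhere, and
$$
\cD(W)=\frac12\iint\frac{\big\|\log\big(W(s)^{-1/2}W(t)W(s)^{-1/2}\big)\big\|^2}{|s-t|^2}\,\frac{|ds|}{2\pi}\frac{|dt|}{2\pi}<\infty ,
$$
where $\|\cdot\|$ is the Frobenius norm. In that case
$$ 1+\cD(W)\le E\le e^{\cD(W)}, $$
and $\log E$ is the minimum of an explicit positive functional over the extensions of $W$ to the Riemann sphere. For $p\ge2$ the condition $\log W\in H^{1/2}$ is necessary but not sufficient.

Section 2 collects what we need about the geometry of positive definite matrices. Section 3 deals with orthogonal matrix polynomials on the unit circle, for which we refer to Delsarte, Genin and Kamp \cite{DGK} and to the survey \cite{DPS}. Most of the classical theorems of the scalar theory \cite{Si} have matrix versions, among them the first theorem of Szeg\H{o} \cite{WM,HL} and the theorems of Baxter \cite{Ge} and Rakhmanov \cite{VA}.

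The strong Szeg\H{o} theorem is the subject of Section 4, and our main result is Theorem \ref{thm:main}. The closest earlier result is due to Widom \cite{Wi2}. It covers the weights in $H^{1/2}$ which are bounded and have a bounded inverse, and it gives $E$ as an operator determinant. Peller \cite{Pe} described regularity conditions of this type by means of a unitary function built from the two spectral factors of $W$. Treil and Volberg \cite{TV} found the condition on $W$ itself for the weaker property of complete regularity, and showed that there too the scalar condition on $\log W$ does not carry over. We know of no earlier necessary and sufficient condition on $W$ for the finiteness of $E$ when $p\ge2$.

The functional which we minimize is known. It is the Wess--Zumino--Witten action for positive matrices (see Gaw\c{e}dzki \cite{Ga}), and Donaldson \cite{Do} connected it with spectral factorization. The smooth case, Theorem \ref{thm:BS}, combines the identity of Polyakov and Wiegmann \cite{PW} with Widom's formula for the derivative of $\log E$ \cite{Wi1}, and it reflects the link between this action and determinant bundles \cite{Mi}. We prove it directly. Our contribution is the criterion, the two inequalities, which do not depend on $p$, and the validity of the variational formula without any assumption of boundedness or smoothness.

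In Section 5 we return to the interval $[-1,1]$. We characterize the measures for which the extreme errors of positive quadrature formulas converge at the strong Szeg\H{o} rate, and we find the asymptotics of the product of the Gaussian error constants. Scalar results of this kind can be found in Johansson \cite{Jo} and Ryckman \cite{Ry}.

\section{Positive definite matrices}
We write $\|\cdot\|$ for the Frobenius norm and $\|\cdot\|_2$ for the spectral norm. The normalized arc length on the unit circle $\T$ is $\sigma$, the unit disc is $\D$, area measure is $dA$, and $\partial,\db$ are the derivatives with respect to $z$ and $\bar z$. A function $u$ on $\T$ with Fourier coefficients $u_k$ belongs to $H^{1/2}$ if the two sides of Douglas' identity
\begin{equation}\label{eq:douglas}
\iint\frac{\|u(s)-u(t)\|^2}{|s-t|^2}\,d\sigma(s)\,d\sigma(t)=\sum_{k=-\infty}^{\infty}|k|\,\|u_k\|^2
\end{equation}
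are finite.

Let $\cP$ be the set of positive definite Hermitian $p\times p$ matrices. If $A,B\in\cP$ and $\lambda_1,\dots,\lambda_p$ are the eigenvalues of $A^{-1}B$, we put
$$
\delta(A,B)^2=\sum_{i=1}^p\log^2\lambda_i,\qquad
\kappa(A,B)=\tr(A^{-1}B+B^{-1}A)-2p .
$$
Since $\log^2\lambda\le\lambda+\lambda^{-1}-2$, we have $\delta^2\le\kappa$.

\begin{proposition}[\cite{Bh}, Chapter 6]\label{prop:geom}
The function $\delta$ is the distance of the Riemannian metric $|X|_A=\|A^{-1/2}XA^{-1/2}\|$. With this metric $\cP$ is complete, simply connected and of nonpositive curvature. Inversion is an isometry, and
$$\|\log A-\log B\|\le\delta(A,B).$$
\end{proposition}

We will often truncate a matrix by means of
$$ A_\eps=\big((A+\eps I)^{-1}+\eps I\big)^{-1},\qquad \eps>0 . $$
Diagonalizing $A$ shows that $|X|_{A+\eps I}\le|X|_A$. Hence the map $A\mapsto A_\eps$ does not increase the length of tangent vectors, and it does not increase $\delta$. Its values lie in the compact convex set
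$$\cP_\eps=\Big\{A:\ \frac{\eps}{1+\eps^2}I\le A\le\frac1\eps I\Big\},$$
on which $\delta(A,B)$ is comparable with $\|A-B\|$.

A {\it weight} is an integrable function $W:\T\to\cP$, defined almost everywhere. With every weight we associate
\begin{align*}
\cD(W)&=\frac12\iint\frac{\delta(W(s),W(t))^2}{|s-t|^2}\,d\sigma(s)\,d\sigma(t),\\
\cJ(W)&=\frac12\iint\frac{\kappa(W(s),W(t))}{|s-t|^2}\,d\sigma(s)\,d\sigma(t),
\end{align*}
so that $0\le\cD(W)\le\cJ(W)\le\infty$. The {\it energy density} of a $C^1$ function $H$ of $z=x+iy$ with values in $\cP$ is
$$ e(H)=\|H^{-1/2}(\partial H)H^{-1/2}\|^2=\tfrac14\big(|H_x|_H^2+|H_y|_H^2\big). $$

\begin{theorem}[\cite{Ha}]\label{thm:ham}
Every smooth map $W:\T\to\cP$ is the restriction of a harmonic map $u:\overline\D\to\cP$ which is smooth up to the boundary.
\end{theorem}

This is Hamilton's solution of the Dirichlet problem for targets of nonpositive curvature with convex boundary, applied to a closed geodesic ball which contains $W(\T)$.

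\begin{proposition}\label{prop:harm}
The map $u$ of Theorem \ref{thm:ham} satisfies
$$\frac1\pi\int_\D e(u)\,dA\le\cD(W).$$
\end{proposition}

\head{Proof}
Because the curvature is nonpositive, the Hessian of $\delta(\cdot,Q)^2$ is at least twice the metric, for every $Q\in\cP$. As $u$ is harmonic, the function $F=\delta(u,Q)^2$ satisfies $\Delta F\ge8e(u)$. Take $Q=W(s)$ and apply Green's formula at the point $rs$, where $0<r<1$. Since $F(rs)\ge0$, we get
$$
\int\frac{1-r^2}{|t-rs|^2}\,\delta(W(t),W(s))^2\,d\sigma(t)\ge\frac4\pi\int_\D\log\left|\frac{1-r\bar sz}{z-rs}\right|e(u)\,dA .
$$
Now integrate over $s$. The mean of the logarithm is $-\log\max(r,|z|)$, and $|t-rs|^2\ge r|t-s|^2$. Therefore
$$
\frac{2(1-r^2)}{r}\,\cD(W)\ge\frac4\pi\log\frac1r\int_{|z|<r}e(u)\,dA .
$$
Divide by $1-r$ and let $r\to1$.\stopproof

\section{Orthogonal matrix polynomials on the unit circle}
Let $d\mu=W\,d\sigma+d\mu_s$ be a finite positive semidefinite $p\times p$ matrix measure on $\T$, with singular part $\mu_s$. With $v(z)=(I\ \ zI\ \dots\ z^{n-1}I)$ we put
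$$
M_n=\int v^*\,d\mu\,v,\qquad D_n(\mu)=\det M_n,\qquad G(\mu)=\exp\int\log\det W\,d\sigma .
$$
We always assume that $\mu$ is {\it nondegenerate}, which means that all $D_n$ are positive. This holds when $d\mu=W\,d\sigma$ for a weight $W$, and then we write $D_n(W)$ and $G(W)$.

The monic orthogonal matrix polynomials $\Phi_n$ and their norms $\Gamma_n$ are defined by
$$
\int\bar z^k\,d\mu\,\Phi_n=0\quad(0\le k<n),\qquad\Gamma_n=\int\Phi_n^*\,d\mu\,\Phi_n .
$$
We have $D_n=\det\Gamma_0\cdots\det\Gamma_{n-1}$ and $\det\Gamma_{n+1}=\det\Gamma_n\det(I-\alpha_n^*\alpha_n)$, where the Verblunsky coefficients $\alpha_n$ are strict contractions (see \cite{DPS}). A {\it Bernstein--Szeg\H{o} weight of order $m$} is the inverse of a trigonometric matrix polynomial of degree at most $m$ which is positive definite everywhere on $\T$.

\begin{theorem}[\cite{WM,HL,DGK,DPS}]\label{thm:known}
\begin{itemize}
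\item[(1)] The numbers $\det\Gamma_n$ decrease to $G(\mu)$.
\item[(2)] If $G(\mu)>0$, then $W=h^*h=g^*g$ almost everywhere on $\T$, where $h(z)$ and $g(1/z)$ have entries in the Hardy space $H^2$ and have outer determinants. These factors are unique up to constant unitary matrices on the left.
\item[(3)] For every $m$ there is a Bernstein--Szeg\H{o} weight $W_m$ of order $m$ with $\int z^kW_m\,d\sigma=\int z^k\,d\mu$ for $|k|\le m$.
\end{itemize}
\end{theorem}

By (1) the sequence $D_n/G^n$ is nondecreasing. We call its limit $E(\mu)$, with $E(\mu)=\infty$ if $G(\mu)=0$. In all cases
\begin{equation}\label{eq:sum}
\log E(\mu)=-\sum_{k=0}^\infty(k+1)\log\det(I-\alpha_k^*\alpha_k).
\end{equation}
The factors in (2) define the {\it canonical extension} of $W$,
$$
H_W(z)=h(z)^*h(z)\quad(|z|<1),\qquad H_W(z)=g(z)^*g(z)\quad(1<|z|\le\infty).
$$
For every weight $W$ we have
\begin{equation}\label{eq:trunc}
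D_n(W_\eps)\to D_n(W),\qquad G(W_\eps)\to G(W)\qquad(\eps\to0).
\end{equation}
The first limit follows from $W_\eps\le W+\eps I$ and dominated convergence. For the second, write $\log\det W_\eps=\log\det(W+\eps I)-\log\det(I+\eps W+\eps^2I)$ and apply monotone convergence to both terms.

For the rest of this section $W$ is a Bernstein--Szeg\H{o} weight of order $m\ge1$. The matrix Fej\'er--Riesz theorem gives
$$ W^{-1}=aa^*=bb^*\quad\mbox{on }\T, $$
where $a(z)$ and $b(1/z)$ are polynomials of degree at most $m$ which are invertible for $|z|\le1$. We normalize them so that $a(0)$ and $b(\infty)$ are positive definite. Then $h=a^{-1}$, $g=b^{-1}$ and $G=(\det a(0))^{-2}=(\det b(\infty))^{-2}$.

\begin{proposition}\label{prop:kernel}
We have $z^nb=\Phi_n\Gamma_n^{-1/2}$ for $n\ge m$, and $E(W)=D_m/G^m$. The reproducing kernel $K(z,\zeta)=v(z)M_m^{-1}v(\zeta)^*$ of the polynomials of degree less than $m$ satisfies
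\begin{equation}\label{eq:kernel}
K(z,z)=mW^{-1}+z\,(b'b^*-a'a^*),\qquad z\in\T .
\end{equation}
\end{proposition}

\head{Proof}
For $n\ge m$ the function $z^nb$ is a polynomial with leading coefficient $b(\infty)$. On $\T$ we have $b^*Wb=I$ and $Wb=g^*$, and $g^*$ extends analytically to $\D$. Hence $z^nb$ is normalized and orthogonal to all lower powers. This gives the first statement and $\det\Gamma_n=G$ for $n\ge m$, so that $E=D_m/G^m$.

The space of vector valued $H^2$ functions, with the inner product defined by $W$, has two orthonormal bases: the columns of $z^ka$, $k\ge0$, and those of the orthonormal polynomials. Computing its reproducing kernel in both ways gives
$$ (1-z\bar\zeta)K(z,\zeta)=a(z)a(\zeta)^*-(z\bar\zeta)^mb(z)b(\zeta)^* . $$
This is an identity between polynomials in $z$ and $\bar\zeta$. Differentiation with respect to $z$ at $z=\zeta\in\T$ yields (\ref{eq:kernel}).\stopproof

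In particular the weight $W_m$ of Theorem \ref{thm:known} is unique, and
\begin{equation}\label{eq:approx}
W_m^{-1}=\Phi_m\Gamma_m^{-1}\Phi_m^*,\qquad G(W_m)=\det\Gamma_m,\qquad E(W_m)\le E(\mu).
\end{equation}

\begin{proposition}\label{prop:lower}
A Bernstein--Szeg\H{o} weight satisfies
$$ 1+\cJ(W)\le E(W)\qquad\mbox{and}\qquad\frac1\pi\int_\C e(H_W)\,dA\le2\cJ(W). $$
\end{proposition}

\head{Proof}
Write $a=\sum a_iz^i$ and $a^{[j]}=\sum_{i\ge j}a_iz^{i-j}$. The polynomials
$$ q_k=z^ka-z^ma^{[m-k]},\qquad k=0,\dots,m-1, $$
have degree less than $m$. Their coefficients form a block triangular matrix with $a(0)$ on the diagonal. Their Gram matrix with respect to $W$ therefore has determinant $D_m/G^m=E(W)$. On the other hand $hq_k=z^kI-z^mha^{[m-k]}$, and the second term only contains powers $z^l$ with $l\ge m$. So the Gram matrix equals $I+B$ with $B\ge0$, and
$$ E(W)=\det(I+B)\ge1+\tr B,\qquad\tr B=\sum_{j=1}^m\int\|ha^{[j]}\|^2\,d\sigma . $$
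Consider the function
$$ F(s,t)=\frac{h(t)a(s)-I}{s-t}=\sum_{j=1}^ms^{j-1}h(t)a^{[j]}(t), $$
which is analytic in the closed bidisc. By Parseval's identity $\tr B=\iint\|F\|^2\,d\sigma\,d\sigma$. For $s,t\in\T$ we have
$$ \|h(t)a(s)-I\|^2+\|h(s)a(t)-I\|^2=\kappa(W(s),W(t))+2\re U(s,t), $$
where $U(s,t)=\tr\big((h(t)-h(s))(a(t)-a(s))\big)$. Now $U/|s-t|^2=-st\,U/(s-t)^2$, and $U/(s-t)^2$ is analytic in the closed bidisc. Hence $U/|s-t|^2$ has integral zero, and $\tr B=\cJ(W)$. This proves the first inequality.

In $\D$ we have $e(H_W)=\|h'h^{-1}\|^2=\|F(z,z)\|^2$. If $F=\sum F_{jk}s^jt^k$, then
$$
\frac1\pi\int_\D\|F(z,z)\|^2\,dA=\sum_{l=0}^\infty\frac1{l+1}\Big\|\sum_{j+k=l}F_{jk}\Big\|^2\le\sum_{j,k}\|F_{jk}\|^2=\cJ(W).
$$
The same argument for the weight $W(1/z)$ bounds the integral over $|z|>1$.\stopproof

\section{The strong Szeg\H{o} theorem}
Let $H$ be a $C^1$ function with values in $\cP$, and let $H=R^*R$ be its Cholesky factorization, with $R$ upper triangular and with positive diagonal. We put
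$$ X=(\db R)R^{-1},\qquad Y=(\partial R)R^{-1}, $$
and we denote the diagonal part of a matrix by a subscript $0$. Then $X$ and $Y$ are upper triangular and $Y_0=X_0^*$. The {\it action} of $H$ is
\begin{equation}\label{eq:action}
S(H)=\frac1\pi\int_\C L(H)\,dA,\qquad L(H)=\|X\|^2+\|X_0\|^2 .
\end{equation}
Since $\partial H=R^*(Y+X^*)R$, we have
\begin{equation}\label{eq:split}
e(H)=\|Y+X^*\|^2=L(H)+\|Y\|^2+\|Y_0\|^2\ge L(H).
\end{equation}
The measures $L(H)\,dA$ and $e(H)\,dA$ are invariant under analytic changes of the variable, so we may work on the Riemann sphere $\hat\C$.

\subsection{The Dirichlet principle for Bernstein--Szeg\H{o} weights}
We call a function on $\hat\C$ {\it piecewise smooth} if it is continuous, and smooth on each of the two closed hemispheres bounded by $\T$. For a family $H_t$, $0\le t\le1$, we require this jointly in $t$ and $z$, and a dot denotes the derivative with respect to $t$.

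\begin{proposition}\label{prop:var}
Every piecewise smooth family $H_t:\hat\C\to\cP$ satisfies
$$
\frac{d}{dt}S(H_t)=\frac1\pi\re\int_\C\tr\big(\db(H^{-1}\dot H)\,H^{-1}\partial H\big)\,dA .
$$
\end{proposition}

\head{Proof}
The matrix $Z=\dot RR^{-1}$ is upper triangular with real diagonal. Equality of the mixed derivatives of $R$ gives
\begin{equation}\label{eq:MC}
\dot X=\db Z+[Z,X],\qquad\partial X-\db Y=[Y,X].
\end{equation}
We have $H^{-1}\dot H=R^{-1}(Z+Z^*)R$ and $H^{-1}\partial H=R^{-1}(Y+X^*)R$. The integrand in the proposition is therefore $I_1+I_2$, where
$$
I_1=\tr\big((\db Z+[Z,X])(Y+X^*)\big),\qquad I_2=\tr\big((\db(Z^*)+[Z^*,X])(Y+X^*)\big).
$$
The trace of a product of two upper triangular matrices only involves their diagonals. Hence $I_1=\tr(\dot X_0X_0^*)+\tr(\dot XX^*)$, and $\re I_1=\frac12\dot L$. Next,
$$ \overline{I_2}=\tr(X\partial Z)+\tr(X[X^*,Z])+\tr(Y^*[X^*,Z])+\tr(Y^*\partial Z), $$
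and from (\ref{eq:MC}) we get
\begin{align*}
\tr(X\partial Z)&=\tr(X_0\dot X_0^*),\\
\tr(X[X^*,Z])&=\tr(X^*[Z,X])=\tr(X^*\dot X)-\tr(X^*\db Z),\\
\tr(Y^*[X^*,Z])&=\tr([Y^*,X^*]Z)=\tr\big((\partial(Y^*)-\db(X^*))Z\big).
\end{align*}
Consequently
$$ \re(I_1+I_2)=\dot L+\re\big(\partial\tr(Y^*Z)-\db\tr(X^*Z)\big). $$
The last bracket, multiplied by $dz\wedge d\bar z$, is the differential of the form $\tr\big((dR\,R^{-1})^*Z\big)$. The integral of this form along $\T$ depends only on the values of $R_t$ on $\T$. By Stokes' theorem the contributions of the two hemispheres cancel.\stopproof

\begin{theorem}\label{thm:BS}
Let $W$ be a Bernstein--Szeg\H{o} weight, and let $H:\hat\C\to\cP$ be piecewise smooth with $H=W$ on $\T$. Then
$$ \log E(W)=S(H_W)\le S(H). $$
\end{theorem}

\head{Proof}
Let $m\ge1$ be the order of $W$ and define $W_t$ by $W_t^{-1}=(1-t)I+tW^{-1}$. These are Bernstein--Szeg\H{o} weights of order $m$. By Proposition \ref{prop:kernel} the factor $b_t$ depends smoothly on $t$. So does $a_t$, as we see by applying that proposition to $W_t(1/z)$. For the canonical extension of $W_t$ the function $H^{-1}\partial H$ is analytic off $\T$: it equals $-a'a^{-1}$ inside and $-b'b^{-1}$ outside. Proposition \ref{prop:var}, Stokes' theorem and (\ref{eq:kernel}) give
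\begin{align*}
\frac d{dt}S(H_{W_t})&=\re\int z\tr\big(W^{-1}\dot W(b'b^{-1}-a'a^{-1})\big)\,d\sigma\\
&=\re\int z\tr\big(\dot W(b'b^*-a'a^*)\big)\,d\sigma\\
&=\int\tr\big(\dot WK(z,z)\big)\,d\sigma-m\int\tr(\dot WW^{-1})\,d\sigma .
\end{align*}
The last line is the derivative of $\log D_m(W_t)-m\log G(W_t)=\log E(W_t)$. Both $S(H_{W_t})$ and $\log E(W_t)$ vanish at $t=0$, so they are equal.

For the inequality, let $f=h$ on the inner hemisphere and $f=g$ on the outer one. Then $H=f^*Nf$, where $N$ is piecewise smooth and $N=I$ on $\T$. Put $N_t=(1-t)I+tN$ and $H_t=f^*N_tf$. Since $f$ is analytic,
$$
\db(H_t^{-1}\dot H_t)=f^{-1}\,\db(N_t^{-1}\dot N_t)\,f,\qquad H_t^{-1}\partial H_t=f^{-1}(N_t^{-1}\partial N_t+f'f^{-1})f .
$$
By Proposition \ref{prop:var},
$$
\frac d{dt}S(H_t)-\frac d{dt}S(N_t)=\frac1\pi\re\int_\C\db\tr(N_t^{-1}\dot N_tf'f^{-1})\,dA=0,
$$
because $\dot N_t=0$ on $\T$. Integration over $t$ gives $S(H)=S(H_W)+S(N)$, and $S(N)\ge0$.\stopproof

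\subsection{The theorem in general}
An {\it admissible extension} of a weight $W$ is a $C^1$ function $H:\hat\C\setminus\T\to\cP$ such that $\int_\C e(H)\,dA<\infty$ and, for almost every $s\in\T$, $H(rs)\to W(s)$ as $r\to1$ from either side.

\begin{theorem}\label{thm:main}
For a nondegenerate positive matrix measure $\mu$ on $\T$ the following statements are equivalent.
\begin{itemize}
\item[(1)] The limit $E(\mu)=\lim D_n(\mu)/G(\mu)^n$ is finite.
\item[(2)] $\sum_{n}n\|\alpha_n\|^2<\infty$.
\item[(3)] $d\mu=W\,d\sigma$ for a weight $W$ with $\cD(W)<\infty$.
\item[(4)] $d\mu=W\,d\sigma$ for a weight $W$ with $\cJ(W)<\infty$.
\item[(5)] $d\mu=W\,d\sigma$ for a weight $W$ which has an admissible extension.
\end{itemize}
If they hold, then
\begin{equation}\label{eq:bounds}
1+\cJ(W)\le E(\mu)\le e^{\cD(W)},
\end{equation}
the canonical extension $H_W$ is admissible, and
\begin{equation}\label{eq:dirichlet}
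\log E(\mu)=S(H_W)=\min_HS(H),
\end{equation}
where the minimum is taken over all admissible extensions of $W$.
\end{theorem}

\head{Proof}
The equivalence of (1) and (2) follows from (\ref{eq:sum}), and (4) implies (3) because $\cD\le\cJ$. All the remaining assertions are contained in the following four steps.

\medskip\noindent
(a) {\it If $H$ is an admissible extension of a weight $W$, then}
\begin{equation}\label{eq:a}
D_n(W)\le G(W)^ne^{S(H)}\qquad(n\ge1).
\end{equation}
Suppose first that $H$ is piecewise smooth. The inverses $V_k$ of the Fej\'er means of $W^{-1}$ are Bernstein--Szeg\H{o} weights, and they converge to $W$ in $C^1$. Choose a smooth function $\chi$ with support in $(\frac12,2)$ and $\chi(1)=1$, and put
$$H_k(rs)=H(rs)+\chi(r)\big(V_k(s)-W(s)\big).$$
For large $k$ this is a piecewise smooth extension of $V_k$ with values in $\cP$, and $S(H_k)\to S(H)$. Theorem \ref{thm:BS} gives (\ref{eq:a}) for $V_k$ and $H_k$, and we let $k\to\infty$.

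Now let $H$ be any admissible extension. Its truncation $H_\eps$ has values in $\cP_\eps$ and satisfies $e(H_\eps)\le e(H)$. So it has a square integrable gradient on each hemisphere, and both of its traces on $\T$ are equal to $W_\eps$. It therefore belongs to the Sobolev space $W^{1,2}(\hat\C)$. By averaging over rotations of the sphere with a smooth positive approximate identity, we obtain smooth functions with values in $\cP_\eps$ which converge to $H_\eps$ in $W^{1,2}$ and, along a subsequence, almost everywhere. Their restrictions to $\T$ converge to $W_\eps$ in $L^2$. Their actions converge to $S(H_\eps)$, because $L$ is a quadratic form in the first derivatives whose coefficients are continuous on $\cP_\eps$. Thus (\ref{eq:a}) holds for $W_\eps$ and $H_\eps$.

As $\eps\to0$ we have $L(H_\eps)\to L(H)$ pointwise and $L(H_\eps)\le e(H)$, so that $S(H_\eps)\to S(H)$. Together with (\ref{eq:trunc}) this proves (\ref{eq:a}). Note that (\ref{eq:a}) forces $G(W)>0$.

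\medskip\noindent
(b) {\it Every weight with $\cD(W)<\infty$ satisfies}
\begin{equation}\label{eq:b}
D_n(W)\le G(W)^ne^{\cD(W)}\qquad(n\ge1).
\end{equation}
If $W$ is smooth, let $u$ be the harmonic map of Theorem \ref{thm:ham}. Put $H(z)=u(z)$ for $|z|\le1$ and $H(z)=u(1/\bar z)$ for $|z|\ge1$. The reflection interchanges the roles of $X$ and $Y$, so (\ref{eq:split}) and Proposition \ref{prop:harm} give
$$ S(H)=\frac1\pi\int_\D e(u)\,dA\le\cD(W). $$
Hence (\ref{eq:b}) follows from (a).

In general $\cD(W_\eps)\le\cD(W)$, and so $W_\eps\in H^{1/2}$. The Fej\'er means $V_k$ of $W_\eps$ have values in $\cP_\eps$ and converge to $W_\eps$ in $H^{1/2}$ and almost everywhere. The integrand of $\cD(V_k)$ is bounded by a constant times $\|V_k(s)-V_k(t)\|^2/|s-t|^2$, and these majorants converge in $L^1(\T^2)$ by (\ref{eq:douglas}). Therefore $\cD(V_k)\to\cD(W_\eps)$, and $D_n(W_\eps)\le G(W_\eps)^ne^{\cD(W)}$. Now use (\ref{eq:trunc}).

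\medskip\noindent
(c) {\it If $E=E(\mu)$ is finite, then $d\mu=W\,d\sigma$ for a weight with $1+\cJ(W)\le E$.}

As in the scalar theory \cite[Chapter 6]{Si}, we use the weights $W_m$ of Theorem \ref{thm:known}. By Proposition \ref{prop:lower} and (\ref{eq:approx}),
\begin{equation}\label{eq:c}
\cD(W_m)\le\cJ(W_m)\le E-1 .
\end{equation}
Put $w_m=\|W_m\|_2$. Since $\log w_m$ is the largest eigenvalue of $\log W_m$, Proposition \ref{prop:geom} shows that the scalar weight $w_m^2$ has $\cD(w_m^2)\le4(E-1)$. From (\ref{eq:b}) with $p=n=1$ and Jensen's inequality we get
$$ \int w_m^2\,d\sigma\le e^{4(E-1)}\Big(\int w_m\,d\sigma\Big)^2\le e^{4(E-1)}\big(\tr\mu(\T)\big)^2 . $$
So the sequence $W_m$ is bounded in $L^2$.

The sequence $\log W_m$ is bounded in $L^1$, because $\|\log A\|\le2\tr A-\log\det A$ and $G(W_m)\ge G(\mu)>0$. By (\ref{eq:c}), (\ref{eq:douglas}) and Proposition \ref{prop:geom} it is then bounded in $H^{1/2}$, which is compactly embedded in $L^2$. A subsequence therefore converges almost everywhere to a finite limit. Along this subsequence $W_m$ converges to a weight $W$ almost everywhere and, by the $L^2$ bound, in $L^1$. This weight has the same moments as $\mu$, so $d\mu=W\,d\sigma$. Fatou's lemma and (\ref{eq:c}) give $\cJ(W)\le E-1$.

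\medskip\noindent
(d) {\it If $E$ is finite, then $H_W$ is admissible and $S(H_W)\le\log E$.}

We continue with the subsequence of (c). The outer factors $h_m$ of $W_m$ are bounded in $H^2$. We may assume that they converge weakly, and hence locally uniformly in $\D$, to some $h$. For every vector $\xi$ and every measurable set $\Omega\subset\T$,
$$ \int_\Omega\|h\xi\|^2\,d\sigma\le\lim\int_\Omega\xi^*W_m\xi\,d\sigma=\int_\Omega\xi^*W\xi\,d\sigma, $$
so that $h^*h\le W$ almost everywhere. Also $|\det h(0)|^2=\lim G(W_m)=G(\mu)$. Jensen's inequality for $\det h\in H^{2/p}$ now gives
$$ \log G(\mu)=\log|\det h(0)|^2\le\int\log\det(h^*h)\,d\sigma\le\log G(\mu). $$
Thus $h^*h=W$ and $\det h$ is outer, so $h$ is the factor of Theorem \ref{thm:known}. The same reasoning applies outside the circle. Hence, along a subsequence, $H_{W_m}$ and its derivatives converge pointwise off $\T$ to $H_W$ and its derivatives. Fatou's lemma, Proposition \ref{prop:lower} and Theorem \ref{thm:BS} give
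$$ \frac1\pi\int_\C e(H_W)\,dA\le2(E-1),\qquad S(H_W)\le\liminf\log E(W_m)\le\log E . $$
Finally $H_W$ has the required radial limits, since $h(z)$ and $g(1/z)$ are in $H^2$.\stopproof

\head{Special case.}
Let $W$ be diagonal, for instance $p=1$. Then $H_W=e^\varphi$, where $\varphi$ is the harmonic extension of $\log W$ to the two hemispheres, and $L(H_W)=\frac12\|\partial\varphi\|^2$. Formula (\ref{eq:dirichlet}) becomes
$$ \log E=\sum_{k=1}^\infty k\,\|(\log W)_k\|^2=\cD(W). $$
We recover the theorem of Szeg\H{o}, Ibragimov and Golinskii, and we see that the upper bound in (\ref{eq:bounds}) is attained.

\head{Example.}
For a scalar function $\gamma\in L^2$ consider the weight
\begin{equation}\label{eq:ex}
W=\begin{pmatrix}1&\gamma\\ \bar\gamma&1+|\gamma|^2\end{pmatrix}.
\end{equation}
Here $\det W=1$ and $\kappa(W(s),W(t))=2|\gamma(s)-\gamma(t)|^2$, so that $\cJ(W)=\sum|k||\gamma_k|^2$. For $\gamma=cz$ we have a Bernstein--Szeg\H{o} weight of order $1$, with $E=D_1=1+|c|^2$. The lower bound in (\ref{eq:bounds}) is therefore attained as well.

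Now take $\gamma=\log|1-z|$. Then $\gamma_k=-1/(2|k|)$ for $k\ne0$, so $\cJ(W)=\infty$ and $D_n/G^n\to\infty$. If we write $\gamma=2\sinh\tau$, then
$$
\log W=\frac{2\tau}{\cosh\tau}\begin{pmatrix}-\sinh\tau&1\\1&\sinh\tau\end{pmatrix},
$$
which is a Lipschitz function of $\tau$. The same formulas define $\tau$ in $\D$, where
$$|\nabla\tau|^2=\frac1{|1-z|^2(4+\log^2|1-z|)}$$
is integrable. Hence $\tau$ and $\log W$ belong to $H^{1/2}$. The condition $\log W\in H^{1/2}$ is necessary for $E<\infty$ by Theorem \ref{thm:main} and Proposition \ref{prop:geom}, and this example shows that it is not sufficient.

\head{Corollary.}
The past and the future of a stationary Gaussian sequence in $\mathbb{R}^p$ with nondegenerate spectral measure $\mu$ have finite mutual information if and only if $d\mu=W\,d\sigma$ for a weight with $\cD(W)<\infty$. The information is then $\frac12S(H_W)$. Indeed, the mutual information of two adjacent blocks of length $n$ is
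$$\frac12\log\frac{D_n^2}{D_{2n}}=\frac12\sum_{j=0}^{n-1}\log\frac{\det\Gamma_j}{\det\Gamma_{j+n}},$$
and this increases to $\frac12\log E(\mu)$.

\section{Gaussian quadrature}
Let $\rho$ be a real symmetric positive semidefinite matrix measure on $[-1,1]$. Let $\mu$ be the measure on $\T$ which is invariant under $z\mapsto1/z$ and has image $\rho$ under $x=\re z$. We assume that $\mu$ is nondegenerate. Its moments are $\int z^k\,d\mu=\int T_{|k|}\,d\rho$, where $T_k$ is the Chebyshev polynomial of the first kind. If
$$ d\rho=w\,d\omega,\qquad d\omega(x)=\frac{dx}{\pi\sqrt{1-x^2}}, $$
with $w$ positive definite almost everywhere, then $\mu$ has the weight $W(e^{i\theta})=w(\cos\theta)$. A change of variables gives
\begin{equation}\label{eq:line}
\cD(W)=\frac14\iint\delta(w(x),w(y))^2\,\frac{1-xy}{(x-y)^2}\,d\omega(x)\,d\omega(y).
\end{equation}

\subsection{Error constants}
Put $\Psi_m(z)=z^mΦ_m(1/z)$. By the symmetry of $\mu$ this polynomial has norm $\Gamma_m$ and is orthogonal to $z,\dots,z^m$, and the real matrix
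$$ C_m=\int\Psi_m^*\,d\mu\,z\Phi_m $$
is symmetric. With $A_m=\Gamma_m^{-1}C_m$, the polynomial $z\Phi_m-\Psi_mA_m$ is orthogonal to $\Psi_m,z,\dots,z^m$. Therefore
\begin{equation}\label{eq:rec}
\Phi_{m+1}=z\Phi_m-\Psi_mA_m,\qquad\Psi_{m+1}=\Psi_m-z\Phi_mA_m,
\end{equation}
\begin{equation}\label{eq:gamma}
\Gamma_{m+1}=\Gamma_m-C_m\Gamma_m^{-1}C_m .
\end{equation}
We call $\eps_m^\pm=\Gamma_m\pm C_m$ the {\it error constants} of $\rho$. A {\it positive formula} is a finite sum $Q(f)=\sum f(x_i)\Lambda_i$ with $x_i\in[-1,1]$ and $\Lambda_i\ge0$. The next proposition restates the description of the matrix moment space by Dette and Studden \cite{DS}.

\begin{proposition}\label{prop:err}
Every positive formula which is exact up to degree $m$ satisfies
$$ -\eps_m^-\le\int T_{m+1}\,d\rho-Q(T_{m+1})\le\eps_m^+, $$
and both bounds are attained. If $\rho$ is given by a weight, then the error of the Gaussian formula of \cite{SVA} for $T_{2n}$ is $\eps_{2n-1}^+$.
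\end{proposition}

\head{Proof}
The polynomials $u_\pm=(z\Phi_m\pm\Psi_m)/\sqrt2$ satisfy $\int u_\pm^*\,d\mu\,u_\pm=\eps_m^\pm$. Let $\nu$ be the symmetric measure on $\T$ which corresponds to $Q$. The moments of $\mu-\nu$ vanish up to order $m$, and the extreme coefficients of $u_\pm$ are $I/\sqrt2$ and $\pm I/\sqrt2$. Hence
$$ \pm\Big(\int T_{m+1}\,d\rho-Q(T_{m+1})\Big)=\eps_m^\pm-\int u_\pm^*\,d\nu\,u_\pm\le\eps_m^\pm . $$
If we subtract $\pm\eps_m^\pm$ from the moments of order $m+1$ and $-m-1$, then $C_m$ is replaced by $\mp\Gamma_m$, and the Toeplitz matrix $M_{m+2}$ remains positive semidefinite. By the matrix Carath\'eodory--Toeplitz theorem it is the moment matrix of a positive measure with finite support. Symmetrizing this measure gives a formula which attains the bound.

Let $\hat P_n$ be the monic polynomial with $\int x^k\hat P_n\,d\rho=0$ for $k<n$. The Gaussian formula is exact up to degree $2n-1$ and satisfies $\hat P_n(x_i)\Lambda_i=0$. Its error for $T_{2n}$ is therefore $2^{2n-1}\int\hat P_n\,d\rho\,\hat P_n^T$. For $m=2n-1$ the function $z^{-n}u_+$ is a polynomial of degree $n$ in $x$ which is orthogonal to all lower powers. So it equals $2^{n-1/2}\hat P_n^T$, and the error is $\eps^+_{2n-1}$.\stopproof

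\subsection{Convergence}
By (\ref{eq:gamma}) the matrices $\Gamma_m$ decrease to a limit with determinant $G(\mu)$. If $G(\mu)>0$, then both error constants converge to this limit. Theorem \ref{thm:main} tells us exactly when they do so at the following rate.

\begin{theorem}\label{thm:quad}
The following statements are equivalent.
\begin{itemize}
\item[(1)] $d\rho=w\,d\omega$, where $w$ is positive definite almost everywhere and the integral (\ref{eq:line}) is finite.
\item[(2)] $\sum_m\|\eps_m^++\eps_m^--2\Gamma\|<\infty$ for some positive definite matrix $\Gamma$.
\item[(3)] $\sum_mm\big(\|\eps_m^+-\Gamma\|^2+\|\eps_m^--\Gamma\|^2\big)<\infty$ for some positive definite matrix $\Gamma$.
\end{itemize}
In that case
$$ \sum_{m=0}^\infty\log\det\Big(\Gamma^{-1}\,\frac{\eps_m^++\eps_m^-}2\Big)=S(H_W)\le\cD(W). $$
\end{theorem}

\head{Proof}
In (2) and (3) the matrix $\Gamma$ can only be the limit of $\Gamma_m=\frac12(\eps_m^++\eps_m^-)$. If this limit is positive definite, then $\log E(\mu)=\sum\log\det(\Gamma^{-1}\Gamma_m)$. Since $\Gamma\le\Gamma_m\le\Gamma_0$, this series converges if and only if $\sum\tr(\Gamma_m-\Gamma)$ does. Theorem \ref{thm:main} now gives the equivalence of (1) and (2), and the last formula.

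By (\ref{eq:gamma}) we have $\sum_m(\Gamma_m-\Gamma)=\sum_k(k+1)C_k\Gamma_k^{-1}C_k$. So (2) holds if and only if $\Gamma>0$ and $\sum k\|C_k\|^2<\infty$, and this follows from (3). Conversely, under (2) the sequence $\tr(\Gamma_m-\Gamma)$ is decreasing and summable, hence $O(1/m)$. Then $\sum m\|\Gamma_m-\Gamma\|^2<\infty$, and (3) follows.\stopproof

We finish with a limit theorem for the Gaussian formulas alone. Let $R_0=\rho([-1,1])$, let $R_n=\eps_{2n-1}^+$ be the error of the $n$th Gaussian formula for $T_{2n}$, and put
$$ \ell_k=\int T_k\,\log\det w\,d\omega . $$

\begin{theorem}\label{thm:gauss}
Under the conditions of Theorem \ref{thm:quad},
$$ \lim_{n\to\infty}\Big(\sum_{j=0}^{n-1}\log\det R_j-n\ell_0-\sum_{j=1}^{n-1}\ell_{2j}\Big)=\frac12\,S(H_W). $$
\end{theorem}

No condition is imposed at the endpoints, and the series $\sum\ell_{2j}$ may diverge. The proof uses the following proposition. In both proofs we write $\beta_k=\Gamma_k^{-1/2}C_k\Gamma_k^{-1/2}$ and $\eta_k=\|\beta_k\|_2$. By (\ref{eq:gamma}) we have $\eta_k<1$ and
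\begin{equation}\label{eq:eta}
\sum_k(k+1)\eta_k^2\le-\sum_k(k+1)\log\det(I-\beta_k^2)=\log E(\mu)<\infty .
\end{equation}

\begin{proposition}\label{prop:end}
Under the conditions of Theorem \ref{thm:quad},
$$ \lim_{m\to\infty}\Big(\log\det\Psi_m(\pm1)+\sum_{k=1}^m(\pm1)^k\ell_k\Big)=0 . $$
\end{proposition}

\head{Proof}
It is enough to treat the point $1$, since we can reflect $\rho$. The letter $c$ denotes constants which depend only on $\rho$.

The weight $W_k$ in (\ref{eq:approx}) is invariant under $z\mapsto1/z$, so its factors are $b=z^{-k}\Phi_k\Gamma_k^{-1/2}$ and $a=\Psi_k\Gamma_k^{-1/2}$. Put $B_k=\Psi_k^{-1}\Phi_k$. Then $\Gamma_k^{1/2}B_k\Gamma_k^{-1/2}$ is analytic in $\overline\D$ and unitary on $\T$. For $0<r<1$ the matrix $Z_k=rB_k(r)$ therefore lies in the convex set of real matrices $Z$ with $\|\Gamma_k^{1/2}Z\Gamma_k^{-1/2}\|_2\le1$, which also contains $0$ and $I$. Because $\sup\eta_k<1$ and $\Gamma\le\Gamma_k\le\Gamma_0$, we have $\|(I-ZA_k)^{-1}\|_2\le1+c\eta_k$ on this set, and $\log\det(I-ZA_k)$ is Lipschitz there with constant $c\eta_k$.

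From (\ref{eq:rec}) we get, at the point $r$,
$$\Psi_{k+1}=\Psi_k(I-Z_kA_k),\qquad B_{k+1}=(I-Z_kA_k)^{-1}(Z_k-A_k),$$
and hence
\begin{align*}
I-B_{k+1}&=(I-Z_kA_k)^{-1}(I-Z_k)(I+A_k),\\
B_{k+1}-Z_k&=(I-Z_kA_k)^{-1}(Z_kA_kZ_k-A_k).
\end{align*}
The first identity gives $\|I-Z_{k+1}\|_2\le1-r+(1+c\eta_k)\|I-Z_k\|_2$, and we have $Z_0=rI$. By (\ref{eq:eta}) and the Cauchy--Schwarz inequality, $\sum_{i=j}^{k-1}\eta_i\le c\,(1+\log\frac{k+1}{j+1})^{1/2}$. Therefore
\begin{equation}\label{eq:z1}
\|I-Z_k\|_2\le c(1-r)\sum_{j=0}^k\Big(\frac{k+1}{j+1}\Big)^{1/2}\le c(1-r)(k+1).
\end{equation}
The second identity gives $\|Z_{k+1}\|_2\le r\|Z_k\|_2+c\eta_k$, so that for $k\ge m$
\begin{equation}\label{eq:z2}
\|Z_k\|_2\le c\,r^{k-m}+c\sum_{j=m}^{k-1}r^{k-1-j}\eta_j .
\end{equation}

By step (d) in the proof of Theorem \ref{thm:main}, a subsequence of $\det\Psi_k(r)$ converges to $\det h(0)/\det h(r)=\exp(-\sum_{k\ge1}\ell_kr^k)$. Also $\Psi_m(1)=(I-A_0)\cdots(I-A_{m-1})$. Hence
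$$
\Big|\log\det\Psi_m(1)+\sum_{k\ge1}\ell_kr^k\Big|\le c\sum_{k<m}\eta_k\|I-Z_k\|_2+c\sum_{k\ge m}\eta_k\|Z_k\|_2 .
$$
Take $r=1-1/m$. By (\ref{eq:z1}), (\ref{eq:z2}) and the inequalities of Cauchy--Schwarz and Young, the right side is at most
$$
\frac cm\sum_{k<m}(k+1)\eta_k+c\Big(m\sum_{k\ge m}\eta_k^2\Big)^{1/2}+c\,m\sum_{k\ge m}\eta_k^2 ,
$$
which tends to $0$ by (\ref{eq:eta}). Finally $\sum k\ell_k^2<\infty$, because $\log\det W\in H^{1/2}$, and so
$$
\Big|\sum_{k\ge1}\ell_kr^k-\sum_{k=1}^m\ell_k\Big|\le\frac1m\sum_{k\le m}k|\ell_k|+\Big(m\sum_{k>m}\ell_k^2\Big)^{1/2}
$$
tends to $0$ for the same reason.\stopproof

\head{Proof of Theorem \ref{thm:gauss}}
Define real numbers $d_k\ge0$ and $y_k$ by $\log\det(I\pm\beta_k)=-\frac12d_k\pm y_k$. Then $\log\det\Gamma_m=\ell_0+\sum_{k\ge m}d_k$ and $\log E=\sum(k+1)d_k$. For $j\ge1$,
$$ \log\det R_j=\ell_0+\sum_{k\ge2j-1}d_k-\tfrac12d_{2j-1}+y_{2j-1}, $$
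and $\log\det R_0=\ell_0+\sum_{k\ge0}d_k$. In the sum over $j$ the coefficient of $d_k$ increases to $1+k/2$. Hence
\begin{equation}\label{eq:last}
\sum_{j=0}^{n-1}\log\det R_j-n\ell_0=\frac12\log E+\frac12\sum_{k=0}^\infty d_k+\sum_{j=1}^{n-1}y_{2j-1}+o(1).
\end{equation}
From (\ref{eq:rec}) we get $\Psi_{k+1}(1)=\Psi_k(1)(I-A_k)$ and $\Psi_{k+1}(-1)=\Psi_k(-1)(I+(-1)^kA_k)$. For $m=2n-2$ this gives
$$ \log\det\Psi_m(1)+\log\det\Psi_m(-1)=-\sum_{k<m}d_k-2\sum_{j=1}^{n-1}y_{2j-1}. $$
By Proposition \ref{prop:end} the left side is $-2\sum_{j=1}^{n-1}\ell_{2j}+o(1)$. We substitute this in (\ref{eq:last}) and use $\log E=S(H_W)$.\stopproof

\head{Corollary.}
Let $(X,J)$ be the Jordan pair formed by the nodes and rootvectors of the $n$th Gaussian formula, as in \cite{SVA}, with the rootvectors chosen so that $\Lambda_i=\sum_jv_{i,j}v_{i,j}^T$. The matrix of the corresponding Lagrange interpolation problem is $V=\mathrm{col}(XJ^l)_{l=0}^{n-1}$. By exactness $VV^T$ is the block Hankel matrix of $\rho$, whose determinant is $2^{-p(n-1)^2}\prod_{j<n}\det R_j$. Under the conditions of Theorem \ref{thm:quad} we therefore have
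$$ (\det V)^2=2^{-p(n-1)^2}\exp\Big(n\ell_0+\sum_{j=1}^{n-1}\ell_{2j}+\frac12S(H_W)+o(1)\Big). $$

\head{Example.}
Let $w$ be the matrix (\ref{eq:ex}) with $\gamma=cx$ and $c$ real. All $\ell_k$ vanish. The squared norm of a vector polynomial $(q_1,q_2)^T$ is the integral of $|q_1+cxq_2|^2+|q_2|^2$. In a Gram determinant we can eliminate $q_1$, after which only the part of $xq_2$ outside the given space of scalar polynomials remains. On the interval this part has one component and on the circle it has two. For $n\ge2$ we find
$$ \prod_{j=0}^{n-1}\det R_j=1+\frac{c^2}4,\qquad D_n=\Big(1+\frac{c^2}4\Big)^2=e^{S(H_W)}, $$
in agreement with Theorem \ref{thm:gauss}.

\begin{thebibliography}{99}
\bibitem{Bh} R. Bhatia, {\it Positive Definite Matrices}, Princeton University Press, 2007.
\bibitem{DPS} D. Damanik, A. Pushnitski and B. Simon, The analytic theory of matrix orthogonal polynomials, {\it Surv. Approx. Theory} 4 (2008), 1--85.
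\bibitem{DGK} P. Delsarte, Y. Genin and Y. Kamp, Orthogonal polynomial matrices on the unit circle, {\it IEEE Trans. Circuits and Systems} 25 (1978), 149--160.
\bibitem{DS} H. Dette and W. J. Studden, Matrix measures, moment spaces and Favard's theorem for the interval $[0,1]$ and $[0,\infty)$, {\it Linear Algebra Appl.} 345 (2002), 169--193.
\bibitem{Do} S. K. Donaldson, Boundary value problems for Yang--Mills fields, {\it J. Geom. Phys.} 8 (1992), 89--122.
\bibitem{Ga} K. Gaw\c{e}dzki, Non-compact WZW conformal field theories, arXiv:hep-th/9110076.
\bibitem{Ge} J. S. Geronimo, Matrix orthogonal polynomials on the unit circle, {\it J. Math. Phys.} 22 (1981), 1359--1365.
\bibitem{GI} B. L. Golinskii and I. A. Ibragimov, On Szeg\H{o}'s limit theorem, {\it Math. USSR Izv.} 5 (1971), 421--444.
\bibitem{Ha} R. S. Hamilton, {\it Harmonic Maps of Manifolds with Boundary}, Lecture Notes in Math. 471, Springer, 1975.
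\bibitem{HL} H. Helson and D. Lowdenslager, Prediction theory and Fourier series in several variables, {\it Acta Math.} 99 (1958), 165--202.
\bibitem{Ib} I. A. Ibragimov, On a theorem of G. Szeg\H{o}, {\it Mat. Zametki} 3 (1968), 693--702.
\bibitem{Jo} K. Johansson, On random matrices from the compact classical groups, {\it Ann. of Math.} 145 (1997), 519--545.
\bibitem{Mi} J. Mickelsson, Kac--Moody groups, topology of the Dirac determinant bundle, and fermionization, {\it Comm. Math. Phys.} 110 (1987), 173--183.
\bibitem{Pe} V. V. Peller, Hankel operators and multivariate stationary processes, {\it Proc. Sympos. Pure Math.} 51, Part 1 (1990), 357--371.
\bibitem{PW} A. M. Polyakov and P. B. Wiegmann, Goldstone fields in two dimensions with multivalued actions, {\it Phys. Lett. B} 141 (1984), 223--228.
\bibitem{Ry} E. Ryckman, A strong Szeg\H{o} theorem for Jacobi matrices, {\it Comm. Math. Phys.} 271 (2007), 791--820.
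\bibitem{Si} B. Simon, {\it Orthogonal Polynomials on the Unit Circle}, Parts 1 and 2, Amer. Math. Soc., 2005.
\bibitem{SVA} A. Sinap and W. Van Assche, Polynomial interpolation and Gaussian quadrature for matrix valued functions, {\it Linear Algebra Appl.} 207 (1994), 71--114.
\bibitem{TV} S. Treil and A. Volberg, Completely regular multivariate stationary processes and the Muckenhoupt condition, {\it Pacific J. Math.} 190 (1999), 361--382.
\bibitem{VA} W. Van Assche, Rakhmanov's theorem for orthogonal matrix polynomials on the unit circle, {\it J. Approx. Theory} 146 (2007), 227--242.
\bibitem{Wi1} H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants, {\it Adv. Math.} 13 (1974), 284--322.
\bibitem{Wi2} H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants II, {\it Adv. Math.} 21 (1976), 1--29.
\bibitem{WM} N. Wiener and P. Masani, The prediction theory of multivariate stochastic processes I, {\it Acta Math.} 98 (1957), 111--150.
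\end{thebibliography}

\end{document}
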